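\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{hyp}{Hypothesis}
\renewcommand{\thehyp}{\Alph{hyp}}
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{defn*}{Definition}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{\lvert\!\lvert\!\lvert #1\rvert\!\rvert\!\rvert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}

\title{Cutoff for Random Cayley Graphs\\ Below the Logarithmic Threshold}
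\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G_k$ be the Cayley graph of a finite group $G$ with $k$ independent, uniform generators, where $\log k\ll\log|G|$. Aldous and Diaconis conjectured that the random walk on $G_k$ has cutoff once $k\gg\log|G|$, and Zhu recently proved this. We show that in this threshold $|G|$ can be replaced by the representation zeta value $\zeta_G(s)=\sum_\rho(\dim\rho)^{-s}$, for any fixed $s\ge0$. Precisely, cutoff holds for every finite group when $k\ge C\log\zeta_G(s)$ and $\log k\gg\sqrt{\log\log|G|}$.

For Abelian groups $\zeta_G(s)=|G|$, but for many non-Abelian families it is bounded. For these, $(\log|G|)^{o(1)}$ generators give cutoff at time $\log_k|G|$, the earliest that counting allows. This applies to $\mathrm{SL}_r(\Z/q\Z)$ with $r\ge3$ fixed and $q$ arbitrary, and to symmetric groups. A variant covers all direct products of non-Abelian simple groups.

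The main step is to make the same replacement in the Alon--Roichman theorem. In the same range, every non-trivial eigenvalue of $G_k$ has modulus at most $C\sqrt{\log\zeta_G(s)/k}+k^{-1/2+\eps}$ with high probability. In particular, $G_k$ is near-Ramanujan when $\zeta_G(s)$ is bounded.
\end{abstract}

\begin{quote}\small
\emph{Keywords:} cutoff, random Cayley graphs, expanders, representation growth.\\
\emph{MSC 2020 subject classifications:} 05C48, 05C81; 20C15; 60B15, 60B20, 60J10.
\end{quote}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and Statement of Results}

\subsection{Motivation, Brief Overview of Results and Notation}

\subsubsection{The Motivating Conjecture of Aldous and Diaconis}

Draw $k$ elements of a finite group $G$ independently and uniformly, and let $G_k$ be the resulting Cayley graph. Aldous and Diaconis \cite{AD} proposed this model to test whether \emph{cutoff}, the abrupt convergence of a random walk (RW) to equilibrium, is typical.

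\begin{conj}[Aldous and Diaconis, 1985]
Let $k\gg\log|G|$ and $\log k\ll\log|G|$. Whatever the group, the RW on $G_k$ has cutoff with high probability, at a time determined to leading order by $k$ and $|G|$.
\end{conj}

Zhu \cite{Zhu} has proved the first half of this statement for all groups. The second half fails for some nilpotent groups; see \cite[\S1.3.1]{HOT}. Hermon and Olesker-Taylor \cite{HOT} took up the question of smaller $k$, and answered it for Abelian groups.

The threshold $\log|G|$ is forced by $\Z_2^r$, which needs $r$ generators. A group far from Abelian has no such obstruction. However, the general methods stop near the same threshold. They rely on generators which the walk applies only once before it mixes. When $k\ll\log|G|/(\log\log|G|)^2$, every generator is applied many times. Our aim is a criterion, valid for all groups, which reaches far into this range.

\subsubsection{Brief Overview of Results}

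\begin{quote}
We prove cutoff with the threshold $\log|G|$ replaced by a count of the low-dimensional representations of $G$. When $k\le\log|G|/\log\log|G|$, our criterion gives the cutoff time $\log_k|G|$. So, in that range, both halves of the conjecture hold under the new threshold.

The proof is spectral. We show that irreducible representations of large dimension are contracted at essentially the Ramanujan rate $k^{-1/2}$, all at once.
\end{quote}

\subsubsection{Notation and Terminology}

Asymptotic statements concern sequences of groups with $n:=|G|\to\infty$, and $k$ varies along the sequence. We abbreviate ``with probability tending to $1$'' by \emph{whp}, and write $a\ll b$ for $a/b\to0$. Logarithms without a base are natural.

Let $\widehat G$ be the set of irreducible unitary representations, up to equivalence, and let $d_\rho$ be the dimension of $\rho$. If $Z_1,\dots,Z_k$ are the generators, set
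\[
A_\rho:=\frac1k\sum_{i=1}^k\rho(Z_i)
\qquad\text{and}\qquad
\lambda(G_k):=\max_{\rho\in\widehat G\setminus\{1\}}\|A_\rho\|,
\]
where $\|\cdot\|$ is the operator norm. For both the directed and the undirected graph, $\lambda(G_k)$ bounds the norm of the transition matrix on functions of mean zero.

\subsection{Statements of Main Results}

Let $d_{G_k}(t)$ be the total variation (TV) distance between the law of the RW at time $t$, given the generators, and the uniform distribution. There is \emph{cutoff whp at time $t_*$}, a non-random time, if $d_{G_k}((1-\eps)t_*)\to1$ and $d_{G_k}((1+\eps)t_*)\to0$ in probability for each $\eps\in(0,1)$. All our results hold for directed and undirected graphs, in discrete and continuous time.

\subsubsection{Cutoff for All Finite Groups}

\begin{defn*}
For $s\ge0$, set $\zeta_G(s):=\sum_{\rho\in\widehat G}d_\rho^{-s}$.
\end{defn*}

This decreases in $s$, from the number of conjugacy classes towards $|G/[G,G]|$.

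\begin{introthm}\label{A}
For each $s\ge0$, there is a constant $C=C(s)$ with the following property. Let $G$ be any finite group, and suppose that
\[
k\ge C\log\zeta_G(s)
\qquad\text{and}\qquad
\sqrt{\log\log|G|}\ll\log k\ll\log|G|.
\]
Then the RW on $G_k$ has cutoff whp. If also $\log_k|G|\ge C\log\zeta_G(s)$, then the cutoff time is $\log_k|G|$.
\end{introthm}

\begin{rmk}
Since $\zeta_G(s)\le|G|$, this contains the cutoff theorem of \cite{Zhu}, up to the value of the constant. If $k\le\log|G|/\log\log|G|$, then $k\le\log_k|G|$, so the last hypothesis is automatic.

The condition $k\ge C\log\zeta_G(s)$ is sharp in general, up to $C$. Indeed, let $G=\Z_2^r\times H$ with $\zeta_H(s)$ bounded and $H$ as large as we please. Then $\log\zeta_G(s)=r\log2+O(1)$, and $G_k$ is disconnected if $k<r$.
\end{rmk}

\subsubsection{Near-Ramanujan Bounds}

The Alon--Roichman theorem gives $\lambda(G_k)\le C\sqrt{\log|G|/k}$ whp. We sharpen it as follows.

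\begin{introthm}\label{B}
For each $s\ge0$ and $\eps>0$, there is a constant $C=C(s,\eps)$ with the following property. Let $G$ be any finite group, and suppose that $k\ge\log\zeta_G(s)$ and $\log k\gg\sqrt{\log\log|G|}$. Then, whp,
\[
\lambda(G_k)\le C\sqrt{\log\zeta_G(s)/k}+k^{-1/2+\eps},
\]
and at most $\zeta_G(s)^C$ singular values of the transition matrix exceed $k^{-1/2+\eps}$.
\end{introthm}

\begin{rmk}
The exponent $1/2$ is optimal: Plancherel's formula gives $\lambda(G_k)^2\ge1/k-1/|G|$ for every choice of generators.
\end{rmk}

\subsubsection{A Universal Cutoff Time}

The parameter $s$ may also grow with the group. Let $s(G)$ be the least integer $s\ge1$ with $\zeta_G(s)\le e^s$. Then $s(G)\le\lceil\log|G|\rceil$, with equality for Abelian groups.

\begin{introthm}\label{C}
Let $G$ be any finite group, and suppose that
\[
\sqrt{\log(1+s(G))\,\log\log|G|}\ll\log k\ll\log|G|.
\]
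Then $\lambda(G_k)=k^{-1/2+o(1)}$ whp, and the RW on $G_k$ has cutoff whp at time $\log_k|G|$. For any subgroup $H$ with $\log[G:H]\gg\log k$, the induced walk on its cosets has cutoff whp at time $\log_k[G:H]$, from every starting point.
\end{introthm}

\begin{rmk}
For Abelian groups, the lower bound on $k$ reads $\log k\gg\log\log|G|$. This is exactly when their known cutoff time $\log|G|/\log(k/\log|G|)$ is asymptotic to $\log_k|G|$.
\end{rmk}

\begin{introcor}\label{D}
Let $\log k\ll\log|G|$. The conclusions of Theorem~\ref{C} hold in each of the following cases.
\begin{enumerate}
\item[(i)] $G$ is a finite quotient of a fixed finite-index subgroup of $\mathrm{SL}_r(\Z)$, with $r\ge3$ fixed, and $\log k\gg\sqrt{\log\log|G|}$.
\item[(ii)] $G$ has a non-Abelian simple subgroup of bounded index, and $\log k\gg\sqrt{\log\log|G|}$.
\item[(iii)] $G$ is any direct product of non-Abelian simple groups, and $\log k\gg\sqrt{\log\log|G|\,\log\log\log|G|}$.
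\end{enumerate}
\end{introcor}

Each range includes $k=\lceil(\log|G|)^c\rceil$ for every $c>0$. Case (i) includes $\mathrm{SL}_r(\Z/q\Z)$ for all $q$, as well as $p$-groups of unbounded step. Case (ii) includes the symmetric groups.

\subsection{Historic Overview}

\subsubsection{Cutoff on Random Cayley Graphs}

For $k\gg\log|G|$, Dou and Hildebrand \cite{DH} and Roichman \cite{Roi} bounded the mixing time of every group by $(1+o(1))\log|G|/\log(k/\log|G|)$. Zhu \cite{Zhu} proved cutoff for every group when $k\ge2^{14}\log|G|$. His proof bounds the variance of the information content during the first $k/4096$ steps.

Below this threshold, cutoff has been studied for groups close to Abelian. The paper \cite{HOT} treats all Abelian groups under a nearly optimal generation condition. Nilpotent groups of bounded rank and step are treated in \cite{HH}, and dihedral groups in \cite{HR}. Hermon, Huang and Salez \cite{HHS} reduce nilpotent groups to their Abelianisation when the degree is small compared with $\log|G/[G,G]|$. We know of no earlier cutoff criterion for general groups which reaches $k=(\log|G|)^c$ with $c<1$.

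\subsubsection{Expansion and Representation Growth}

Landau and Russell \cite{LR} and Loh and Schulman \cite{LoS} replaced $|G|$ in the Alon--Roichman theorem \cite{AR} by $\sum_\rho d_\rho$. This sum is at least $|G|^{1/2}$, so the order of the threshold is unchanged. Boundedly many random elements give expanders in simple groups of Lie type of bounded rank \cite{BG,BGGT}, and in groups whose non-trivial representations all have dimension at least a fixed power of $|G|$ \cite{Sab}. Such a spectral gap determines the mixing time only up to a constant factor.

Links between expansion and representation growth are studied by Meshulam and Wigderson \cite{MW} and Jezernik \cite{Jez}. Lovett, Moore and Russell \cite{LMR} showed that even a single irreducible representation may need order $\log\log|G|$ random elements.

\subsubsection{Ideas Taken from Earlier Work}

The word count in Lemma~\ref{lem:words} is the trace method, as in \cite{AR}. Lemma~\ref{lem:corr} rests on the principle that high-dimensional representations decorrelate, as in \cite{SX,Gow}. The random partition in \S\ref{sec:dec} is a standard decoupling device; see \cite{dlPG}. Deducing cutoff from Ramanujan-type bounds goes back to \cite{LP}. The argument of \S\ref{sec:many} follows the entropic criterion of Salez \cite{Sal}, as applied in \cite{Zhu}.

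\subsection{Additional Remarks}

\subsubsection{Precise Definition of the Walk}

In discrete time, the walk starts at the identity, and each step multiplies on the right by a uniform entry of $(Z_1,\dots,Z_k)$ in the directed case, or of $(Z_1^{\pm1},\dots,Z_k^{\pm1})$ in the undirected case. We write $\mu^t$ for its law after $t$ steps, given the generators. The continuous-time walk takes these steps at rate $1$.

\subsubsection{Scope and Quoted Results}

Theorems~\ref{B} and~\ref{C}, and the part of Theorem~\ref{A} with cutoff time $\log_k|G|$, use only basic representation theory. The rest of Theorem~\ref{A} uses Zhu's variance bound, quoted as Theorem~\ref{thm:zhu}. Corollary~\ref{D} uses two known estimates on $\zeta_G$, stated in its proof.

We do not settle the cutoff problem for all groups and all diverging $k$. When $\log\zeta_G(s)$ is of order $\log|G|$, Theorem~\ref{A} gives no more than \cite{Zhu}.

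\section{A Tail Bound in a Single Representation}\label{sec:single}

This section contains the main argument. It is organised as follows.
\begin{itemize}
\item \S\ref{sec:state} states the bound, and \S\ref{sec:outline} describes the method.
\item \S\ref{sec:prelim} gives two preliminary lemmas.
\item \S\ref{sec:ladder} analyses one block of generators.
\item \S\ref{sec:prod} treats products of independent blocks.
\item \S\ref{sec:dec} passes from such products to $A_\rho$.
\end{itemize}

\subsection{Precise Statement and Remarks}\label{sec:state}

From now on, for the given $s\ge0$, we write
\[
\zeta:=\zeta_G(s),\qquad \Lambda:=3s+10,\qquad h:=\lceil\log k\rceil.
\]

\begin{thm}\label{thm:single}
Let $\rho\in\widehat G$ have dimension $d$. Let $g$ and $J$ be positive integers with
\begin{equation}\label{eq:hyp}
k\ge2^{12}g^2h,\qquad
g\ge5(s+1)h^2\Lambda^J,\qquad
\Lambda^J\max\{\log\zeta,\,40gh^2\}\le\log d<4hg^J.
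\end{equation}
Then
\[
\PP\bigl(\|A_\rho\|>250\,g\sqrt{h/k}\bigr)\le d^{-s-2}.
\]
\end{thm}

\begin{rmk}
We will take $g$ to be a small power of $k$. The failure probability is then summable over $\rho$. Such a bound cannot hold without a hypothesis on the group. In the faithful irreducible representation of an extraspecial $2$-group, $\|A_\rho\|=1$ with probability at least $e^{-O(k^2)}$, however large $d$ is.
\end{rmk}

\subsection{Outline of Proof}\label{sec:outline}

Call the average $M$ of $\rho$ over $m$ independent, uniform elements a \emph{block}. A block contracts by a factor $\theta$, slightly larger than $m^{-1/2}$, outside a small exceptional subspace.

Suppose that a vector lies in a known subspace of dimension $e^{-a}d$. The $m$ random translates of this subspace by a fresh block are nearly orthogonal. So the block contracts the vector by $\theta$, except for a part which lands in a subspace of dimension $e^{-ga}d$. We think of this part as climbing one rung of a ladder. The subspace on rung $J$ is zero. Hence, in a long product of independent blocks, a vector can escape contraction fewer than $J$ times.

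The difficulty is the failure probability. Markov's inequality gives only $e^{-ga}$, which on the low rungs is far too large for a union bound over $\widehat G$. On these rungs, we therefore keep more than a dimension. We dominate the exceptional projection by a small scalar plus an operator whose random conjugates are nearly uncorrelated with every fixed operator. The zeta function lets us pass this property from one rung to the next, at the cost of a factor $\Lambda$ in the exponent. Once $a$ has caught up with that exponent, Markov's inequality takes over.

Finally, we write a power of $A_\rho^*A_\rho$ as an average of products of independent blocks.

\subsection{Words and Correlations}\label{sec:prelim}

Fix $\rho\in\widehat G$, acting on a space $V$ of dimension $d$. For $X\in\End(V)$ and $b\in G$, write
\[
\tau(X):=\tfrac1d\tr X,\qquad \|X\|_2:=\tau(X^*X)^{1/2},\qquad X^b:=\rho(b)X\rho(b)^{-1}.
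\]
Inequalities between self-adjoint operators refer to the positive semidefinite order. A \emph{contraction} is an operator of norm at most $1$. For uniform $b\in G$, Schur's lemma and Schur orthogonality give
\begin{equation}\label{eq:schur}
\E X^b=\tau(X)I
\qquad\text{and}\qquad
\E|\tau(\rho(b)Y)|^2=\|Y\|_2^2/d^2.
\end{equation}

\begin{lem}\label{lem:words}
Let $M=\frac1m\sum_{i=1}^m\rho(b_i)$ with $b_1,\dots,b_m$ independent and uniform.
\begin{enumerate}
\item[(i)] For $1\le p\le m$, we have $(MM^*)^p=E+F$, with $E$ and $F$ self-adjoint and $\|E\|\le(ep/m)^p$. Here $F$ is a combination of operators $\rho(w)$, each $w$ uniform on $G$, with non-random, non-negative coefficients of sum at most $1$.
\item[(ii)] If $\rho\ne1$, then $\PP(\|M\|>3\sqrt{p/m})\le de^{-p}$ for every integer $p\ge1$.
\end{enumerate}
\end{lem}

\begin{proof}
The operator $(MM^*)^p$ is the average of $\rho(b_{i_1}b_{i_2}^{-1}\cdots b_{i_{2p-1}}b_{i_{2p}}^{-1})$ over $i\in[m]^{2p}$. Let $F$ collect the terms in which some index occurs exactly once. Each such word is uniform on $G$. The other terms use at most $p$ distinct indices, so they form a proportion at most $\binom mp(p/m)^{2p}\le(ep/m)^p$. Reversing $i$ inverts the word and preserves both classes, so $E$ and $F$ are self-adjoint.

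If $\rho\ne1$, then $\E F=0$, so $\E\|M\|^{2p}\le\E\tr(MM^*)^p\le d(ep/m)^p$. Markov's inequality gives (ii) for $p\le m$. For $p>m$, the event is empty.
\end{proof}

\begin{defn}
The \emph{correlation norm} of $X\in\End(V)$ is
\[
[X]:=\sup_{\|Y\|_2\le1}\bigl(\E|\tau(X^bY)|^2\bigr)^{1/2},
\qquad\text{where $b$ is uniform on $G$.}
\]
\end{defn}

This norm is invariant under $X\mapsto X^b$, and taking $Y=I$ shows that $|\tau(X)|\le[X]$.

The next lemma is the only place in this section where $\zeta$ enters. It turns a bound against each fixed $Y$ into a bound on the correlation norm, in which $Y$ may depend on the random operator.

\begin{lem}\label{lem:corr}
Let $R$ be a random operator with $\|R\|\le B$. Suppose that $\E|\tau(RY)|^2\le\eta^2\|Y\|_2^2$ for every fixed $Y$. Then, for all $D\ge1$,
\[
\E[R]^2\le\zeta D^{s+2}\eta^2+B^2/D.
\]
\end{lem}

\begin{proof}
Decompose $\End(V)$ into its isotypic components $E_\sigma$ under conjugation, and let $X_\sigma$ denote the component of $X$ in $E_\sigma$. The multiplicity of $\sigma$ in $\rho\otimes\bar\rho$ equals that of $\rho$ in $\sigma\otimes\rho$, which is at most $d_\sigma$. Hence $\dim E_\sigma\le d_\sigma^2$.

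Identify $E_\sigma$ isometrically with matrices having $d_\sigma$ rows, on which $b$ acts by left multiplication by $\sigma(b)$. Schur orthogonality and submultiplicativity of the Hilbert--Schmidt norm give
\[
\E|\tau(X^bY^*)|^2\le\sum_\sigma\|X_\sigma\|_2^2\|Y_\sigma\|_2^2/d_\sigma.
\]
Consequently,
\[
[X]^2\le\max_\sigma\frac{\|X_\sigma\|_2^2}{d_\sigma}
\le\sum_{\sigma:\,d_\sigma\le D}\|X_\sigma\|_2^2+\frac{\|X\|_2^2}{D}.
\]
The space $\bigoplus_{d_\sigma\le D}E_\sigma$ has dimension at most $\sum_{d_\sigma\le D}d_\sigma^2\le\zeta D^{s+2}$. Take $X=R$, and apply the hypothesis to the adjoints of a fixed orthonormal basis of this space.
\end{proof}

\subsection{The Ladder}\label{sec:ladder}

For the rest of \S\ref{sec:single}, assume \eqref{eq:hyp}. Set
\begin{gather*}
L:=2g,\qquad m:=\lfloor k/L\rfloor,\qquad r:=8gh,\qquad K:=8r,\qquad\theta:=\sqrt{K/m},\\
a_j:=4hg^j,\qquad\beta_j:=10ha_j,\qquad u_j:=\Lambda^{-j}\log d,\qquad\delta:=e^{-u_J/(10h)}.
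\end{gather*}
From \eqref{eq:hyp}, we have $g\ge Jh\ge2$ and $\max\{2^{11}gh,\,k/(4g)\}\le m\le e^h$. Therefore,
\begin{equation}\label{eq:par}
e^{-h/2}\le\theta\le\min\bigl\{\tfrac14,\,16g\sqrt{h/k}\bigr\},\qquad
m^L\le e^{a_1},\qquad
\max\{\log\zeta,\beta_1\}\le u_J,\qquad
a_J>\log d.
\end{equation}
The sequence $\beta_j$ increases and $u_j$ decreases. Let $J_0$ be the largest $j$ with $\beta_j\le u_j$. By \eqref{eq:par}, $1\le J_0<J$. By maximality,
\begin{equation}\label{eq:switch}
a_{J_0+1}>u_{J_0+1}/(10h)\ge\log(1/\delta).
\end{equation}
From here on, a \emph{block} is an operator $M=\frac1m\sum_{i=1}^m\rho(b_i)$ with this value of $m$, where the $b_i$ are independent and uniform.

\begin{defn}
For $0\le j\le J$ and $0\le\ell\le L$, define a set $\C_{j,\ell}$ of contractions as follows.
\begin{itemize}
\item If $j=0$, it contains all contractions.
\item If $1\le j\le J_0$, it contains those $X$ for which there is a self-adjoint $R$ with
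\[
XX^*\le m^\ell\bigl(e^{-2a_j}I+R\bigr),\qquad\|R\|\le e^{\beta_j},\qquad[R]\le e^{-u_j}.
\]
\item If $J_0<j\le J$, it contains those $X$ of rank at most $e^{-a_j}d$.
\end{itemize}
\end{defn}

The index $j$ is the rung, and $\ell$ counts the blocks applied so far. Note that $\C_{J,\ell}=\{0\}$.

\begin{prop}\label{prop:step}
Let $j<J$ and $\ell<L$, let $X\in\C_{j,\ell}$ be fixed, and let $M$ be a block. There is an orthogonal projection $\Pi$, determined by $X$ and $b_1,\dots,b_m$, such that:
\begin{enumerate}
\item[(i)] $MX$ and $\theta^{-1}(I-\Pi)MX$ always belong to $\C_{j,\ell+1}$;
\item[(ii)] $\Pi MX\in\C_{j+1,\ell+1}$ with probability at least $1-\delta$.
\end{enumerate}
\end{prop}

For $j\ge1$, the proof uses the following inequality, which expresses the near-orthogonality of random translates.

\begin{lem}\label{lem:over}
Let $j\ge1$ and $\alpha:=e^{-a_j/2}$. Let $P$ and $T$ be fixed self-adjoint operators with $0\le P\le I$ and $P\le\alpha I+T$. Let $\Pi$ be the spectral projection of $\Sigma:=\sum_{i=1}^mP^{b_i}$ onto $(K,\infty)$. Then
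\[
\Pi\le e^{-2a_{j+1}}I+R'.
\]
Here $R'$ is a combination, with non-random, non-negative coefficients of sum at most $e^{4ha_{j+1}}$, of terms $U^*T^bU$. In each term, $U$ is a random contraction, and $b$ is uniform and independent of $U$.
\end{lem}

\begin{proof}
Set $p:=2a_{j+1}$ and $P_i:=P^{b_i}$. Then
\[
\Pi\le K^{-p}\Sigma^p=K^{-p}\sum_{i\in[m]^p}\tfrac12(W_i+W_i^*),
\qquad\text{where}\quad W_i:=P_{i_p}\cdots P_{i_1}.
\]
At most $m^rr^p$ sequences $i$ have fewer than $r$ distinct entries. We bound each of their terms by $I$.

Fix any other sequence, and write $W:=W_i$. Let $1=t_1<\dots<t_r$ be the positions at which its first $r$ distinct entries first appear, and write $c_v:=b_{i_{t_v}}$. Set $U_v:=P_{i_{t_v-1}}\cdots P_{i_1}$ for $1\le v\le r$, so that $U_1=I$, and set $U_{r+1}:=W$. Then $c_v$ is independent of $U_v$. Also, $U_{v+1}$ is a contraction times $P^{c_v}U_v$. Since $P^2\le P$,
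\[
U_{v+1}^*U_{v+1}\le U_v^*P^{c_v}U_v\le\alpha\,U_v^*U_v+U_v^*T^{c_v}U_v.
\]
Iterating gives $W^*W\le\alpha^rI+\sum_{v=1}^r\alpha^{r-v}U_v^*T^{c_v}U_v$. Expanding $(W-\alpha^{r/2}I)^*(W-\alpha^{r/2}I)\ge0$, we deduce that
\[
\tfrac12(W+W^*)
\le\tfrac12\bigl(\alpha^{r/2}I+\alpha^{-r/2}W^*W\bigr)
\le\alpha^{r/2}I+\tfrac12\alpha^{-r/2}\sum_{v=1}^r\alpha^{r-v}U_v^*T^{c_v}U_v.
\]

Now sum over $i$. We have $\alpha^{r/2}=e^{-hp}$ and $m^p\le e^{hp}$. Since $g\ge h$, we also have $m^r\le e^{8gh^2}\le e^p$. As $p\ge64$, the scalar terms add up to at most
\[
K^{-p}\bigl(m^rr^p+m^p\alpha^{r/2}\bigr)\le(e/8)^p+8^{-p}\le e^{-p}.
\]
As $\alpha\le\frac12$, the other coefficients have sum at most $m^p\alpha^{-r/2}\le e^{2hp}=e^{4ha_{j+1}}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
\emph{Choice of $\Pi$ and proof of (i).}
For $j=0$, let $\Pi$ be the spectral projection of $MM^*$ onto $(\theta^2,\infty)$. Then $\|(I-\Pi)M\|\le\theta$, which gives (i).

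For $j\ge1$, put $P:=XX^*$, and define $\Sigma$ and $\Pi$ as in Lemma~\ref{lem:over}. By Cauchy--Schwarz, $MPM^*\le\Sigma/m$. So $X':=\theta^{-1}(I-\Pi)MX$ satisfies
\[
X'X'^*\le K^{-1}(I-\Pi)\Sigma(I-\Pi),
\]
and the right-hand side is at most both $I$ and $\Sigma$. Thus $MX$ and $X'$ are contractions, of rank at most that of $X$. This proves (i) for $j>J_0$. For $1\le j\le J_0$, both $MPM^*$ and $X'X'^*$ are at most
\[
\Sigma\le m^{\ell+1}\Bigl(e^{-2a_j}I+\frac1m\sum_{i=1}^mR^{b_i}\Bigr).
\]
The average of the $R^{b_i}$ obeys the same two norm bounds as $R$, so (i) follows.

\medskip
\emph{Proof of (ii) for $j<J_0$.}
We claim that $\Pi\le e^{-2a_{j+1}}I+R'$ for a self-adjoint $R'$ satisfying
\begin{equation}\label{eq:rem}
\|R'\|\le e^{\beta_{j+1}}
\qquad\text{and}\qquad
\bigl(\E|\tau(R'Y)|^2\bigr)^{1/2}\le e^{\beta_{j+1}-u_j}\|Y\|_2
\quad\text{for all fixed }Y.
\end{equation}

If $j=0$, use $\Pi\le\theta^{-2r}(MM^*)^r$ and Lemma~\ref{lem:words}(i) with $p=r$. We have $\theta^{-2r}\|E\|\le(e/8)^r\le e^{-2a_1}$. Take $R':=\theta^{-2r}F$. Since $\theta^{-2r}\le e^{hr}\le e^{\beta_1}$ and $d=e^{u_0}$, the bounds \eqref{eq:rem} follow from \eqref{eq:schur} and Minkowski's inequality.

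If $j\ge1$, apply Lemma~\ref{lem:over} with $T:=m^\ell R$. This is allowed because $m^\ell e^{-2a_j}\le e^{-a_j}\le\alpha$. We have $\|T\|\le e^{a_1+\beta_j}$ and $[T]\le e^{a_1-u_j}$. For each term of $R'$, conditioning on $U$ gives
\[
\E|\tau(U^*T^bUY)|^2=\E|\tau(T^b\,UYU^*)|^2\le[T]^2\|Y\|_2^2.
\]
Since $4ha_{j+1}+a_1+\beta_j\le\beta_{j+1}$, Minkowski's inequality again gives \eqref{eq:rem}.

Write $u:=u_{j+1}$. Then $u_j=\Lambda u$, and both $\beta_{j+1}$ and $\log\zeta$ are at most $u$. Lemma~\ref{lem:corr} with $D:=e^{6u}$ yields
\[
\E[R']^2\le\exp\bigl(u\,(1+6(s+2)+2-2\Lambda)\bigr)+e^{-4u}\le2e^{-4u}.
\]
So $\PP([R']>e^{-u})\le2e^{-2u}\le\delta$. On the complementary event, $\Pi MX\in\C_{j+1,\ell+1}$, because
\[
(\Pi MX)(\Pi MX)^*\le\Pi\le e^{-2a_{j+1}}I+R'\le m^{\ell+1}\bigl(e^{-2a_{j+1}}I+R'\bigr).
\]

\medskip
\emph{Proof of (ii) for $j\ge J_0$.}
We first check that $\tau(P)\le\alpha$. For $j>J_0$, this follows from the rank bound. For $j=J_0$, we have $u_j\ge\beta_j\ge2a_j$, so
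\[
\tau(P)\le m^\ell\bigl(e^{-2a_j}+e^{-u_j}\bigr)\le2e^{-a_j}\le\alpha.
\]
Apply Lemma~\ref{lem:over} with $T:=P-\alpha I$. By \eqref{eq:schur}, each term of $R'$ satisfies $\E\tau(U^*T^bU)=\tau(T)\,\E\tau(U^*U)\le0$. Hence $\E\tau(\Pi)\le e^{-2a_{j+1}}$. By Markov's inequality, $\Pi$ has rank at most $e^{-a_{j+1}}d$, except with probability $e^{-a_{j+1}}$. This is at most $\delta$, by \eqref{eq:switch}.
\end{proof}

\subsection{Products of Independent Blocks}\label{sec:prod}

Set $q:=u_J/(5h^2)$. By \eqref{eq:par}, $q\ge1$ and $\delta^{1/q}=e^{-h/2}\le\theta$. For a random operator $X$, write $\tn{X}:=(\E\|X\|^q)^{1/q}$.

\begin{prop}\label{prop:prod}
Let $M_1,\dots,M_t$ be independent blocks, with $0\le t\le L$. Then
\[
\tn{M_t\cdots M_1}\le(3\theta)^t\,\theta^{-J}.
\]
\end{prop}

\begin{proof}
We show by induction on $t$ that
\[
\tn{M_t\cdots M_1X}\le f(t,j):=(3\theta)^t\theta^{j-J}
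\qquad\text{whenever $X\in\C_{j,\ell}$ and $\ell+t\le L$.}
\]
This is clear if $t=0$ or $j=J$. Otherwise, apply Proposition~\ref{prop:step} to $M_1$, and let $\mathcal E$ be the event in its part (ii). Write
\[
M_1X=\theta\mathbf 1_{\mathcal E}\cdot\theta^{-1}(I-\Pi)M_1X
+\mathbf 1_{\mathcal E}\cdot\Pi M_1X
+\mathbf 1_{\mathcal E^c}\cdot M_1X.
\]
Apply the induction hypothesis to each term, conditionally on $b_1,\dots,b_m$, the elements defining $M_1$. Minkowski's inequality gives
\[
\tn{M_t\cdots M_1X}\le(\theta+\delta^{1/q})f(t-1,j)+f(t-1,j+1)\le f(t,j).
\]
The proposition is the case $X=I\in\C_{0,0}$.
\end{proof}

\subsection{From Products to the Full Average}\label{sec:dec}

\begin{proof}[Proof of Theorem~\ref{thm:single}]
Let $i_1,\dots,i_L$ be independent and uniform in $[k]$. Averaging over these indices only,
\[
(A_\rho^*A_\rho)^{L/2}=\E_i\bigl(\rho(Z_{i_1})^{-1}\rho(Z_{i_2})\cdots\rho(Z_{i_{L-1}})^{-1}\rho(Z_{i_L})\bigr).
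\]
Let $\mathcal S$ be the set of positions whose index occurs exactly once. Condition on $\mathcal S$ and on the indices at the other positions. Then $(i_t)_{t\in\mathcal S}$ is a uniform injection into the set of remaining indices.

We may sample this injection by first choosing uniformly random disjoint sets $B_t$ of $m$ remaining indices, for $t\in\mathcal S$, and then choosing each $i_t$ uniformly from $B_t$. There is room to do so, because $|\mathcal S|m+(L-|\mathcal S|)\le Lm\le k$.

Condition also on the sets $B_t$, and average over the last choice. The result is a product of $|\mathcal S|$ independent blocks, interleaved with operators $\rho(c)$, where the group elements $c$ are independent of the blocks. Here we use that the inverse of a uniform element is uniform. Given these elements, each $\rho(c)$ can be absorbed into an adjacent block without changing the joint law of the blocks. So the norm of the product has the law of $\|M_{|\mathcal S|}\cdots M_1\|$. By Minkowski's inequality and Proposition~\ref{prop:prod},
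\[
\tn{(A_\rho^*A_\rho)^{L/2}}\le\theta^{-J}\,\E_i(3\theta)^{|\mathcal S|}.
\]

Let $N$ be the number of positions whose index has occurred earlier. Then $|\mathcal S|\ge L-2N$. Given the earlier indices, each position contributes to $N$ with probability at most $L/k\le1/m\le\theta^2$. As $3\theta\le1$,
\[
\E_i(3\theta)^{|\mathcal S|}\le(3\theta)^L\,\E_i(3\theta)^{-2N}\le(3\theta)^L(10/9)^L.
\]
Also, $\theta^{-J}\le e^{Jh/2}\le e^{L/4}$. Since $\|(A_\rho^*A_\rho)^{L/2}\|=\|A_\rho\|^L$, we obtain $\E\|A_\rho\|^{Lq}\le(5\theta)^{Lq}$. By Markov's inequality and \eqref{eq:hyp},
\[
\PP(\|A_\rho\|>5e\theta)\le e^{-Lq}=\exp\Bigl(-\frac{2g\log d}{5h^2\Lambda^J}\Bigr)\le d^{-2(s+1)}\le d^{-s-2}.
\]
Finally, $5e\theta\le250g\sqrt{h/k}$ by \eqref{eq:par}.
\end{proof}

\section{Near-Ramanujan Bounds for All Representations}

We now sum Theorem~\ref{thm:single} over the representations of large dimension. The others are few enough for the trace method.

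\subsection{Precise Statements}

In the following hypothesis, $s$ may vary along the sequence.

\begin{hyp}\label{hypA}
We have $k\to\infty$, $\log\zeta\le k$ and
\[
\log(s+2)\cdot\max\{1,\ \log\log n/\log k\}\ll\log k.
\]
\end{hyp}

This holds under the assumptions of Theorem~\ref{B}. It also holds under those of Theorem~\ref{C} with $s=s(G)$. Indeed, $s(G)\le\lceil\log n\rceil$, so those assumptions force $\log\zeta\le s(G)=k^{o(1)}$.

\begin{thm}\label{thm:all}
Assume Hypothesis~\ref{hypA}, and fix $\eps\in(0,\frac14]$. Set
\[
x:=\Lambda^{\lceil8/\eps\rceil}\log\zeta+k^\eps
\qquad\text{and}\qquad
z:=\log\zeta+(s+2)x.
\]
Then $\sum_{\rho:\,\log d_\rho<x}d_\rho^2\le e^z$. Whp, every non-trivial $\rho\in\widehat G$ satisfies
\[
\|A_\rho\|\le
\begin{cases}
5\sqrt{z/k}&\text{if }\log d_\rho<x,\\
k^{-1/2+\eps}&\text{if }\log d_\rho\ge x.
\end{cases}
\]
\end{thm}

\begin{cor}\label{cor:all}
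Assume Hypothesis~\ref{hypA}, and fix $\eps\in(0,\frac14]$.
\begin{enumerate}
\item[(i)] If $\log\zeta\le k^\eps$, then $\lambda(G_k)\le k^{-1/2+\eps}$ whp.
\item[(ii)] If $s$ is fixed, there is a constant $C_\eps=C_\eps(s)\ge1$ and a set $\D_\eps\subseteq\widehat G\setminus\{1\}$ with $1+\sum_{\rho\in\D_\eps}d_\rho^2\le\zeta^{C_\eps}$, such that the following holds whp. Every $\rho\in\D_\eps$ has $\|A_\rho\|\le C_\eps\sqrt{\log\zeta/k}$, and every other non-trivial $\rho$ has $\|A_\rho\|\le k^{-1/2+\eps}$.
\end{enumerate}
\end{cor}

\subsection{Union Bounds}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
The first claim holds because $d_\rho^2\le e^{(s+2)x}d_\rho^{-s}$ when $\log d_\rho<x$. To each non-trivial representation of this size, apply Lemma~\ref{lem:words}(ii) with $m=k$ and $p=\lceil2z\rceil$. For large $k$, we have $3\sqrt{p/k}\le5\sqrt{z/k}$. The total failure probability is at most $e^{z-p}\le e^{-z}\to0$.

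Now let $d:=d_\rho$ satisfy $\log d\ge x$. We check \eqref{eq:hyp} with
\[
g:=\lceil k^{\eps/4}\rceil
\qquad\text{and}\qquad
J:=\lceil\log\log d/\log g\rceil.
\]
Clearly $\log d<4hg^J$. Since $J\le1+4\log\log n/(\eps\log k)$, Hypothesis~\ref{hypA} gives $s+1\le\Lambda^J=k^{o(1)}$, uniformly in $\rho$. So, for large $k$, the first two conditions of \eqref{eq:hyp} hold, and $40gh^2\Lambda^J\le k^\eps\le\log d$.

It remains to check that $\Lambda^J\log\zeta\le\log d$. If $\log d\le k^2$, then $J\le\lceil8/\eps\rceil$, and this follows from $\log d\ge x$. If $\log d>k^2$, it follows from $\Lambda^J\log\zeta\le k^{1+o(1)}$.

For large $k$, we have $250g\sqrt{h/k}\le k^{-1/2+\eps}$. By Theorem~\ref{thm:single}, the total failure probability is at most
\[
\sum_{\rho:\,\log d_\rho\ge x}d_\rho^{-s-2}\le\zeta e^{-2x}\le e^{-x}\to0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:all}]
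If $\log\zeta\le k^\eps$, then $z\le k^{\eps+o(1)}$, so $5\sqrt{z/k}\le k^{-1/2+\eps}$ for large $k$. This proves (i), and also (ii) in this case, with $\D_\eps$ empty. If $s$ is fixed and $\log\zeta>k^\eps$, then $z\le C'\log\zeta$ for some $C'=C'(s,\eps)\ge1$. Take $C_\eps:=5C'$ and $\D_\eps:=\{\rho\ne1:\log d_\rho<x\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
We may assume that $\eps\le\frac14$. The transition matrix is unitarily equivalent to the direct sum, over $\rho\in\widehat G$, of $d_\rho$ copies of $A_\rho$ in the directed case, or of $\frac12(A_\rho+A_\rho^*)$ in the undirected case. Thus $\rho$ accounts for $d_\rho^2$ singular values, each at most $\|A_\rho\|$. Both claims follow from Corollary~\ref{cor:all}(ii).
\end{proof}

\section{TV Cutoff}

Here we prove Theorems~\ref{A} and~\ref{C} and Corollary~\ref{D}. Write $t_0:=\log_kn$; by assumption, $t_0\to\infty$. In continuous time, the number of steps taken by a diverging time $t$ is $(1+o(1))t$ whp. Since the TV distance is non-increasing, upper bounds on mixing pass from discrete to continuous time. We treat the lower bounds directly.

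\subsection{Lower Bound on Total-Variation Mixing}\label{sec:lower}

Consider the walk on $G$, or on a coset space, with $N$ points, where $\log N\gg\log k\gg1$. In at most $t$ steps, it can reach at most $(2k+1)^t$ points. For $t=(1-\eps/2)\log_kN$, this number is $o(N)$. So the TV distance at time $(1-\eps)\log_kN$ tends to $1$, in discrete and continuous time, for every choice of generators and starting point.

\subsection{Upper Bound on Total-Variation Mixing}\label{sec:upper}

\begin{proof}[Proof of Theorem~\ref{C}]
By Corollary~\ref{cor:all}(i) with $s=s(G)$, we have $\lambda(G_k)\le k^{-1/2+\eps}$ whp for each $\eps\in(0,\frac18]$. The matching lower bound on $\lambda(G_k)$ was noted after Theorem~\ref{B}.

Functions on a coset space lift to functions on $G$. So, by Cauchy--Schwarz, on a coset space with $N$ points the TV distance after $t$ steps is at most $\frac12\sqrt N\lambda(G_k)^t$. This tends to $0$ if $t\ge(1+4\eps)\log_kN$, because $(1-2\eps)(1+4\eps)\ge1+\eps$. Together with \S\ref{sec:lower}, this proves cutoff.
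\end{proof}

\begin{proof}[Proof of Corollary~\ref{D}]
We bound $s(G)$ in each case.

(i) Lubotzky and Martin \cite{LM} proved that an arithmetic group in characteristic zero with the congruence subgroup property has at most polynomially many irreducible representations of dimension at most $d$. This applies to finite-index subgroups of $\mathrm{SL}_r(\Z)$ for $r\ge3$. Hence, for a suitable fixed $s$, the value $\zeta_G(s)$ is bounded over all finite quotients $G$. So $s(G)$ is bounded.

(ii) Liebeck and Shalev \cite{LS} proved that $\zeta_S(s)\to1$ as $|S|\to\infty$ over non-Abelian finite simple groups $S$, for each fixed $s>1$. For any subgroup $H\le G$, we have $\zeta_G(s)\le[G:H]\zeta_H(s)$. Indeed, by Frobenius reciprocity, at most $[G:H]$ irreducible representations of $G$ lie over a given $\sigma\in\widehat H$, and each has dimension at least $d_\sigma$. So $s(G)$ is bounded.

(iii) By the same result, $\zeta_S(s)\le1+O(2^{-s})$, uniformly over $S$ and $s\ge2$. The zeta function is multiplicative over direct products, and there are at most $\log n$ factors. So $s(G)=O(\log\log n)$.
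\end{proof}

We turn to Theorem~\ref{A}. Fix $s$, let $C_0:=C_{1/4}$ be the constant from Corollary~\ref{cor:all}(ii), and take $C:=10^4C_0^2$.

\begin{prop}\label{prop:upper}
Under the first two hypotheses of Theorem~\ref{A}, $\lambda(G_k)\le1/e$ whp. For each $\eps\in(0,\frac18]$, we have $d_{G_k}(t)\to0$ in probability at integer times $t\ge\max\{(1+4\eps)t_0,\ C_0\log\zeta\}$.
\end{prop}

\begin{proof}
Since $C_0\sqrt{\log\zeta/k}\le1/100$, the first claim follows from Corollary~\ref{cor:all}(ii). Apply that corollary with both $\eps$ and $\frac14$. Split the non-trivial representations into those outside $\D_\eps$, those in $\D_\eps\setminus\D_{1/4}$, and those in $\D_\eps\cap\D_{1/4}$. By Cauchy--Schwarz and Plancherel's formula, whp,
\[
4d_{G_k}(t)^2\le\sum_{\rho\ne1}d_\rho^2\|A_\rho\|^{2t}
\le nk^{-(1-2\eps)t}+\zeta^{C_\eps}k^{-t/2}+\zeta^{C_0}e^{-2t}.
\]
These three terms are at most $n^{-\eps}$, $\exp(t(C_\eps/C_0-\frac12\log k))$ and $e^{-t}$, respectively. Each tends to $0$.
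\end{proof}

If $t_0\ge C_0\log\zeta$, this proposition and \S\ref{sec:lower} give cutoff at $t_0$. In particular, they prove the last assertion of Theorem~\ref{A}.

\subsection{Groups with Many Small Representations}\label{sec:many}

If $t_0<C_0\log\zeta$, the small representations may delay mixing beyond $t_0$. However, Proposition~\ref{prop:upper} then shows that the walk mixes within a small multiple of $k$ steps. This is the range of the following result, which makes no assumption on the size of the group.

\begin{thm}[{Zhu \cite[Theorem~1.3]{Zhu}}]\label{thm:zhu}
There is an absolute constant $C_1$ such that the following holds for every finite group, for the directed and undirected walks. Let $S(t)$ be the position after $t$ steps, and set $Q(t):=-\log\mu^t(S(t))$. If $1\le t\le k/4096$, then the variance of $Q(t)$, under the joint law of the generators and the walk, is at most $C_1t\log^2(2k)$.
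\end{thm}

\begin{proof}[Proof of Theorem~\ref{A}]
The case $t_0\ge C_0\log\zeta$ was treated above. If $\log k\ge(\log\log n)^2$, then $\log\zeta\le\log n=k^{o(1)}$. Corollary~\ref{cor:all}(i) then gives cutoff at $t_0$, as in the proof of Theorem~\ref{C}. Splitting the sequence according to these cases, we may assume that
\[
t_0<C_0\log\zeta\qquad\text{and}\qquad\log k<(\log\log n)^2.
\]

Work in discrete time, and let $t_*$ be the least $t$ with $\E d_{G_k}(t)\le\frac12$. By \S\ref{sec:lower} and Proposition~\ref{prop:upper}, for large $n$,
\[
t_0/2\le t_*\le\lceil2C_0\log\zeta\rceil\le k/4096.
\]
Set $w:=\lceil t_*^{3/4}\rceil$. Our assumptions give $\sqrt{t_*}\log k\ll w$. By Theorem~\ref{thm:zhu} and Chebyshev's inequality, $|Q(t)-\E Q(t)|\le w$ with probability $1-o(1)$, uniformly over $1\le t\le t_*$. For each such $t$, one of two alternatives holds.
\begin{enumerate}
\item[(a)] \emph{$\E Q(t)\le\log n-2w$.} The set $E:=\{y\in G:\mu^t(y)\ge e^w/n\}$ has at most $ne^{-w}$ elements, and $\E\mu^t(E)=1-o(1)$. So $\E d_{G_k}(t)=1-o(1)$.
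\item[(b)] \emph{$\E Q(t)>\log n-2w$.} Let $\nu$ be the restriction of $\mu^t$ to $\{y\in G:\mu^t(y)\le e^{3w}/n\}$. Its expected mass is $1-o(1)$, and its density with respect to the uniform distribution has $L_2$ norm at most $e^{3w/2}$. If $\lambda(G_k)\le1/e$, then $2w$ further steps bring this density within $e^{-w/2}$ of a constant in $L_2$. So $\E d_{G_k}(t+2w)=o(1)$.
\end{enumerate}
By the definition of $t_*$, for large $n$, alternative (b) holds at $t_*$, and alternative (a) holds at $t':=t_*-2w-1$. Since $w\ll t_*$, this proves cutoff at $t_*$ in discrete time, and the upper bound in continuous time.

For the continuous-time lower bound, take the set $E$ from (a) at time $t'$. For each integer $0\le u\le t'$, we have $\mu^{t'}=\mu^u*\mu^{t'-u}$. Hence some right translate $E_u$ of $E$ has $\mu^u(E_u)\ge\mu^{t'}(E)$. The union of the $E_u$ has at most $(t'+1)ne^{-w}=o(n)$ elements. By time $(1-\eps)t_*$, the continuous-time walk has taken at most $t'$ steps whp, so it lies in this union whp.
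\end{proof}

\section{Concluding Remarks and Open Questions}

\subsection{Compact Groups}

The proof of Theorem~\ref{thm:single} applies unchanged to Haar-random elements of a compact group with $\zeta_G(s)<\infty$. In Theorem~\ref{thm:all}, the order of the group served only to bound the dimensions. For example, $k$ Haar-random elements of $\mathrm{SU}(2)$ whp satisfy $\|A_\rho\|\le k^{-1/2+o(1)}$ for all non-trivial irreducible $\rho$ of dimension at most $N$, provided $N\to\infty$ and $\log k\gg\sqrt{\log\log N}$.

\subsection{Open Questions}

\subsubsection*{1: How Small Can $k$ Be?}

The condition $\log k\gg\sqrt{\log\log|G|}$ arises because the ladder has of order $\log\log|G|/\log k$ rungs, each use of Lemma~\ref{lem:corr} costs a factor $\Lambda$, and the total cost must be $k^{o(1)}$. If $\zeta_G(s)$ is bounded for some fixed $s$, does $1\ll\log k\ll\log|G|$ already give cutoff at $\log_k|G|$?

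\subsubsection*{2: Groups with Large Abelian Sections}

For lamplighter groups such as $\Z_2\wr H$, we have $\log\zeta_G(s)\sim\log|G|$ for every fixed $s$. So our criterion does not take them below the logarithmic threshold. In \cite{HOT}, Abelian groups have cutoff for much smaller $k$, by a different mechanism. Does cutoff hold for every finite group whenever $1\ll\log k\ll\log|G|$ and $G_k$ is connected whp?

\end{document}
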